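\documentclass[runningheads]{llncs}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\providecommand{\keywords}[1]{\par\addvspace\baselineskip
\noindent{\bf Keywords:}\enspace\ignorespaces#1}

\newtheorem{tw}{Theorem}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{df}[tw]{Definition}
\newtheorem{fact}[tw]{Fact}
\newtheorem{cor}[tw]{Corollary}

\newcommand{\Alg}{\mathbf{A}}
\newcommand{\Bo}{\mathbb{B}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\code}[1]{\lceil #1\rceil}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Succ}{\mathrm{Succ}}
\newcommand{\PCF}{\mathrm{PCF}}
\newcommand{\ini}{\mathit{in}}
\newcommand{\acc}{\mathit{acc}}
\newcommand{\err}{\mathit{err}}
\newcommand{\ttt}{\mathsf{tt}}
\newcommand{\fff}{\mathsf{ff}}

\begin{document}
\mainmatter

\title{The Inhabitation Problem with First-Order Constants:
a Dichotomy for Finite Algebras and for Finitary PCF}
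\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Inhabitation Problem with First-Order Constants}
\institute{}
\maketitle

\begin{abstract}
We prove that inhabitation, or equivalently $\lambda$-definability, over a
finite algebra is decidable if and only if the algebra has a cube term. Here
every ground type carries a copy of the algebra, and four ground types suffice
for undecidability. We also prove that a first-order extension of finitary PCF
has a decidable observational equivalence if and only if it defines a
near-unanimity operation.
\end{abstract}
\keywords{lambda calculus, intersection types, type inhabitation problem,
lambda definability, finitary PCF, cube term}

\subsection*{Introduction}

The inhabitation problem asks whether some program meets a specification given
as a type. An intersection type is a list of requirements, all to be met by the
same term. Urzyczyn \cite{U99} proved the problem undecidable for such types.
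Ku\'smierek \cite{K} showed that it is decidable and EXPTIME-hard at rank two.
Urzyczyn \cite{U09} then showed that rank two is EXPSPACE-complete and rank three
is undecidable.

The semantic form of the question is the definability problem of Plotkin and
Statman: is a given functional over a finite set the value of a simply typed
term? Loader \cite{L1} proved this undecidable, and Joly \cite{J} did so for a
two-element set. The theorems of Loader and Urzyczyn follow from each other
\cite{SMGB}.

Thus decidability survives only for specifications of very low rank. But a
programming language also has primitive operations, and they affect the answer.
For finitary PCF, which has Boolean constants and a sequential conditional,
Loader \cite{L2} proved that even observational equivalence is undecidable. After
adding parallel-or, every element of the finite Scott model is definable
\cite{P}, and both problems become decidable. Between these two languages lie
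infinite chains and antichains of degrees of parallelism \cite{B,PP}. As far as
we know, no criterion has been found that separates the decidable cases from the
undecidable ones, either for these degrees or for general primitives.

We give such a criterion in both settings, with no bound on the rank.
\begin{itemize}
\item Let every ground type carry the operations of a finite algebra. Then
inhabitation is decidable if and only if the algebra has a \emph{cube term}
(Theorems \ref{tw:dec} and \ref{tw:undec}). So it is decidable over all finite
groups, rings and lattices, and undecidable over nontrivial semilattices and over
Boolean implication.
\item Extend finitary PCF by finitely many monotone first-order functions. Then
observational equivalence is decidable if and only if the extension defines a
\emph{near-unanimity operation} (Theorem \ref{tw:pcf}). So Loader's theorem
survives the addition of stable functions and parallel convergence testing, even
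together. It fails for some voting operations that are strictly weaker than
parallel-or. The empty extension gives a short proof of Loader's theorem itself.
\end{itemize}

The algorithm searches simultaneously for an inhabitant and for a finite
certificate of emptiness. A chain condition of Aichinger and Mayr \cite{AM}
guarantees that one of them exists. For undecidability we make terms describe
circuits with nondeterministic gates. The constants might allow a term to combine
several branches, each of which meets only some of the requirements. We show that
without a cube term a single branch is responsible for all of them. Further
requirements force that branch to be a correctly wired circuit.

Undecidability for an arbitrary algebra is proved with four ground types, and we
do not classify all algebras when only one is available. The algorithm works for
any number of ground types, and the theorem on PCF uses just one.

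\section{Basics}

\subsection{Intersection Types over an Algebra}

Let $\Alg$ be a finite nonempty set $A$ with finitely many operations, possibly
including nullary ones. We consider simple types over an infinite supply of
ground types. For each ground type $\alpha$ and each $m$-ary operation of $\Alg$
there is a constant of type $\alpha^m\to\alpha$. A list of types to the left of
an arrow stands for successive arguments.

Put $A_\alpha=A$ for ground $\alpha$, and let $A_{\sigma\to\tau}$ consist of all
functions from $A_\sigma$ to $A_\tau$. A \emph{context} $\Gamma$ is a finite set
of typed variables, and $\Val(\Gamma)$ is the set of its valuations. The value of
a term $M$ under $\rho$ is $\sem{M}\rho$. An element is \emph{definable} if it is
the value of a closed term.

Every term has a \emph{long} form ($\beta$-normal and $\eta$-long), with the same
value and no new free variables. A long term of ground type is $hM_1\ldots M_m$,
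where the \emph{head} $h$ is a variable or a constant. Each $M_j$ has the form
$\lambda\vec y.N$ with $N$ long and of ground type.

We read intersection types semantically, as subsets of the sets $A_\sigma$. The
atom $\alpha^a$ denotes $\{a\}\subseteq A_\alpha$. For $X\subseteq A_\sigma$ and
$Y\subseteq A_\tau$, the type $X\to Y$ consists of the functions that map $X$
into $Y$. The type $X\cap Y$ is formed when $\sigma=\tau$. A type is
\emph{inhabited} if it contains a definable element. As in \cite{K}, it is
convenient to display the simultaneous requirements one by one.

\begin{df}\rm
A \emph{task} consists of a context $\Gamma$, a ground type $\alpha$, and a set
of \emph{rows} $(\rho,a)\in\Val(\Gamma)\times A$. We call $a$ the \emph{target}
of the row. A \emph{solution} is a term $M$ of type $\alpha$, with free variables
in $\Gamma$, such that $\sem M\rho=a$ for every row $(\rho,a)$.
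\end{df}

\begin{fact}\label{f:equiv}
Inhabitation, definability and solvability of tasks over $\Alg$ are either all
decidable or all undecidable.
\end{fact}
\paragraph{Proof.}
A type or a task describes a computable finite set of elements and asks whether
one of them is definable. Conversely, the table of an element $e$ is a task.
Also, $\{e\}$ is an intersection type, by induction on simple types:
$\{e\}=\bigcap_d(\{d\}\to\{e(d)\})$. \qed

\subsection{Cube Terms}

A \emph{term operation} of $\Alg$ is a composition of its operations and
projections. It is \emph{idempotent} if $s(a,\ldots,a)=a$ for all $a\in A$.

\begin{df}\rm
A term operation $s$ of arity $m\geq1$ is a \emph{cube term} if for each $j\leq m$
it satisfies an identity $s(z_1,\ldots,z_m)=x$, where every $z_i$ is one of two
variables $x,y$ and $z_j=y$.
\end{df}

One example is $x_1x_2^{-1}x_3$ in a group. Another is any \emph{near-unanimity
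operation}: an operation of arity at least three that returns $x$ whenever at
most one argument differs from $x$. The median of a lattice is such an operation.
The algebra $(\{0,1\},\rightarrow)$ has no cube term, because each of its term
operations is bounded below by a projection. A dual argument applies to
nontrivial meet-semilattices.

Having a cube term is equivalent to having an \emph{edge term}. For a finite
algebra it is also equivalent to having \emph{few subpowers}, which means that
$\Alg^n$ has at most $2^{p(n)}$ subalgebras for some polynomial $p$
\cite{BIMMVW}. The property can be decided from the tables of $\Alg$ \cite{KZ}.

We use one known theorem on each side of the dichotomy. Let $S$ be a finite
nonempty set. A \emph{clonoid} from $S$ to $\Alg$ is a set of functions
$S^n\to A$, for varying $n\geq1$, that is closed under the pointwise operations
of $\Alg$ and under permuting arguments, identifying arguments and adding dummy
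arguments.

\begin{tw}[Aichinger and Mayr, Theorem 5.3 in \cite{AM}]\label{tw:AM}
If $\Alg$ has a cube term, then there is no infinite strictly descending chain of
clonoids from $S$ to $\Alg$.
\end{tw}

\begin{tw}[Markovi\'c, Mar\'oti and McKenzie, Theorem 2.1 in \cite{MMM}]
\label{tw:MMM}
A finite idempotent algebra without a cube term has subuniverses
$\emptyset\neq C\subsetneq E$ with the following property. Every term operation
$s$ has a coordinate $j$ such that $s(\vec x)\in C$ whenever all $x_i$ are in $E$
and $x_j\in C$.
\end{tw}

\begin{cor}\label{c:critical}
If $\Alg$ has no cube term, then there are distinct $\mathbf 0,\mathbf 1\in A$
such that every idempotent term operation $s$ has a \emph{critical} coordinate
$j$, that is,
\[
\vec x\in\{\mathbf 0,\mathbf 1\}^m \mbox{ and } s(\vec x)=\mathbf 1
\quad\mbox{imply}\quad x_j=\mathbf 1 .
\]
\end{cor}
\paragraph{Proof.}
Theorem \ref{tw:MMM} applies to $A$ with any finite set of idempotent term
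operations. There are finitely many pairs $(C,E)$, so one pair works for all
these operations. Take $\mathbf 0\in C$ and $\mathbf 1\in E\setminus C$. \qed

\section{Deciding Inhabitation}\label{s:alg}

\subsection{The Algorithm}

Fix a task with context $\Gamma_0$ and ground type $\alpha_0$. Let $\Theta$
consist of $\alpha_0$ and all subexpressions of the types in $\Gamma_0$. In a
long solution, all variables and all subterms of ground type have their types in
$\Theta$. In this section and the next we consider only variables and ground
types from $\Theta$.

Let $D(\Gamma,\alpha)$ be the set of functions $\Val(\Gamma)\to A$ denoted by
terms of type $\alpha$ with free variables in $\Gamma$. We look for a finitely
described upper bound on the whole family $D$. Studying definability through
families indexed by contexts goes back to Jung and Tiuryn \cite{JT}.

A \emph{renaming} $\pi\colon\Gamma\to\Delta$ is any type-preserving map, not
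necessarily injective. For $g\colon\Val(\Gamma)\to A$ and $\rho\in\Val(\Delta)$
put $g^\pi(\rho)=g(\rho\circ\pi)$. The family $D$ is closed under renamings and
under the pointwise operations of $\Alg$.

It is also closed under applying a variable. Let $x\in\Gamma$ have type
\[
(\vec\sigma_1\to\alpha_1)\to\cdots\to(\vec\sigma_m\to\alpha_m)\to\alpha ,
\]
where $m\geq0$, and let $\vec y_j$ be fresh variables of types $\vec\sigma_j$.
For functions $g_j\colon\Val(\Gamma\cup\vec y_j)\to A$ define
\[
x\langle g_1,\ldots,g_m\rangle(\rho)=
\rho(x)\bigl(\vec d\mapsto g_1(\rho,\vec d)\bigr)\cdots
\bigl(\vec d\mapsto g_m(\rho,\vec d)\bigr).
\]
If $N_j$ denotes $g_j$, this function is denoted by
$x(\lambda\vec y_1.N_1)\ldots(\lambda\vec y_m.N_m)$. For a renaming
$\pi\colon\Gamma\to\Delta$, choose the $\vec y_j$ outside $\Delta$ as well, and
let $\pi_j$ extend $\pi$ by the identity on $\vec y_j$. Then
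\begin{equation}\label{e:rename}
x\langle g_1,\ldots,g_m\rangle^\pi=
\pi(x)\langle g_1^{\pi_1},\ldots,g_m^{\pi_m}\rangle .
\end{equation}

List all variables of each type $\tau$ as $x^\tau_1,x^\tau_2,\ldots$\,. A context
is \emph{$N$-small} if its variables have indices at most $N$. There are finitely
many such contexts.

\begin{df}\rm
A \emph{table of size $N$} assigns to each $N$-small $\Delta$ and each $\alpha$ a
set $P(\Delta,\alpha)$ of functions $\Val(\Delta)\to A$, closed under the
pointwise operations of $\Alg$. For an arbitrary context $\Gamma$ put
\[
P^*(\Gamma,\alpha)=\{g : g^\pi\in P(\Delta,\alpha)\mbox{ for all $N$-small
$\Delta$ and all }\pi\colon\Gamma\to\Delta\}.
\]
The table is a \emph{certificate} if the following hold.
\begin{enumerate}
\item[(a)] If $\Delta$ is $N$-small, $x\in\Delta$ has a type as displayed above,
and $g_j\in P^*(\Delta\cup\vec y_j,\alpha_j)$ for all $j$, then
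$x\langle g_1,\ldots,g_m\rangle\in P(\Delta,\alpha)$.
\item[(b)] No member of $P^*(\Gamma_0,\alpha_0)$ satisfies all rows of the task.
\end{enumerate}
\end{df}

Each set $P^*(\Gamma,\alpha)$ is finite and computable. The family $P^*$ is
closed under pointwise operations and under renamings. In particular, the names
of the fresh variables in (a) do not matter. So we can decide whether a table is
a certificate.

\paragraph{The Algorithm.} For $N=1,2,\ldots$ do the following.
\begin{enumerate}
\item If a long term with at most $N$ symbols solves the task, return it.
\item If a table of size $N$ is a certificate, answer ``no solution''.
\end{enumerate}

\subsection{Soundness}

\begin{lem}\label{l:sound}
A task that has a certificate has no solution.
\end{lem}
\paragraph{Proof.}
Let $P$ be a certificate. Take any $\Gamma$, any $x\in\Gamma$, and any
$g_j\in P^*(\Gamma\cup\vec y_j,\alpha_j)$. For a renaming $\pi$ into a small
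context $\Delta$ we have $g_j^{\pi_j}\in P^*(\Delta\cup\vec y_j,\alpha_j)$. By
(a) and (\ref{e:rename}), $x\langle g_1,\ldots,g_m\rangle^\pi\in
P(\Delta,\alpha)$. Thus $x\langle g_1,\ldots,g_m\rangle\in P^*(\Gamma,\alpha)$.

So $P^*$ is closed under applying variables as well as constants. Induction on
long terms gives $D\subseteq P^*$, and (b) excludes a solution. \qed

\section{Termination}

The next argument is a many-sorted form of the observation of Sparks \cite{Sp}
that Theorem \ref{tw:AM} gives every clonoid a finite description. Let $D_N$ be
the table obtained by restricting $D$ to $N$-small contexts.

\begin{lem}\label{l:finite}
If $\Alg$ has a cube term, then $D_N^*=D$ for some $N$.
\end{lem}
\paragraph{Proof.}
We have $D_1^*\supseteq D_2^*\supseteq\cdots\supseteq D$. The identity renaming
shows that $D_N^*$ and $D$ agree on $N$-small contexts. Hence the intersection of
the chain is $D$.

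Take a ground type $\alpha$ and a nonempty set $\Xi\subseteq\Theta$. Put
\[
S=\prod_{\tau\in\Xi}A_\tau,\qquad
\Gamma^\Xi_n=\{x^\tau_i:\tau\in\Xi,\ i\leq n\}.
\]
Then $\Val(\Gamma^\Xi_n)=S^n$, and $\bigcup_{n\geq1} D_N^*(\Gamma^\Xi_n,\alpha)$
is a clonoid from $S$ to $\Alg$. By Theorem \ref{tw:AM}, these clonoids stabilize
as $N$ grows. There are finitely many pairs $(\Xi,\alpha)$. So for a single $N$
we have $D_N^*(\Gamma^\Xi_n,\alpha)=D(\Gamma^\Xi_n,\alpha)$ for all $\Xi$,
$\alpha$ and $n$.

The empty context is $N$-small. For any other context $\Gamma$, let $\Xi$ be the
set of types of its variables. For large $n$ there are renamings
$\iota\colon\Gamma\to\Gamma^\Xi_n$ and $\pi\colon\Gamma^\Xi_n\to\Gamma$ with
$\pi\circ\iota=\mathrm{id}$. If $g\in D_N^*(\Gamma,\alpha)$, then
$g^\iota\in D(\Gamma^\Xi_n,\alpha)$, and therefore
$g=(g^\iota)^\pi\in D(\Gamma,\alpha)$. \qed

\subsection{The Decidable Case}

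\begin{tw}\label{tw:dec}
If $\Alg$ has a cube term, then inhabitation and definability over $\Alg$ are
decidable.
\end{tw}
\paragraph{Proof.}
If the task has a solution, the algorithm finds one. Otherwise take $N$ from
Lemma \ref{l:finite}. Since $D_N^*=D$, the table $D_N$ satisfies (a) and (b), so
the algorithm stops. Its answers are correct by Lemma \ref{l:sound}. Now apply
Fact \ref{f:equiv}. \qed

\section{Undecidability}\label{s:undec}

\subsection{Circuits with Nondeterministic Gates}

Both of our reductions start from the following problem. It is related to
universality of dag automata \cite{ANR}, but we prove its undecidability
directly. Obtaining unbounded workspace by repeatedly splitting a row is an idea
from \cite{L1,U09}.

\begin{df}\rm
A \emph{gate system} is a tuple $G=(Q,\delta,\ini,\acc,\err)$, where
\begin{itemize}
\item $Q$ is a finite set of states containing $\ini$, $\acc$ and $\err$, with
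$\acc\neq\err$;
\item $\delta(p,q)$ is a nonempty subset of $Q$ for all $p,q\in Q$;
\item $\delta(p,q)=\{\err\}$ if $p=\err$ or $q=\err$.
\end{itemize}
A \emph{wiring} of length $n\geq0$ is a sequence of pairs $(l_m,r_m)$,
$m=1,\ldots,n$, with $0\leq l_m,r_m<m$. A \emph{run} of the wiring is a sequence
$p_0,\ldots,p_n$ with $p_0=\ini$ and $p_m\in\delta(p_{l_m},p_{r_m})$. A
\emph{circuit} is a wiring together with an output index $j\in\{0,\ldots,n\}$. It
is \emph{accepting} if $p_j=\acc$ in every run.
\end{df}

\begin{lem}\label{l:circuits}
It is undecidable whether a gate system has an accepting circuit.
\end{lem}
\paragraph{Proof.}
We reduce from halting of deterministic two-counter machines started with empty
counters \cite{Mi}. Represent a number $n$ by the function
$\hat n\colon\mathbb N\to\{-,0,+\}$, where $\hat n(d)$ is the sign of $n-d$. Let
\[
\Succ=\{(+,+),\,(0,+),\,(-,0),\,(-,-)\}.
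\]
Then $n=0$ if and only if $\hat n$ omits $+$. Also, $m=n+1$ if and only if
$(\hat n(d),\hat m(d))\in\Succ$ for all $d$; for sufficiency take $d=n$ and
$d=n+1$. A configuration with control state $s$ and counters $n,m$ is represented
by $d\mapsto(s,\hat n(d),\hat m(d))$.

The states of the gate system are $\ini,\acc,\err$, the three signs, and the
triples $(s,a,b)$ of a control state and two signs. With $s_0$ the initial
control state, put
\begin{gather*}
\delta(\ini,\ini)=\delta(-,\ini)=\{-,0\},\qquad
\delta(0,\ini)=\delta(+,\ini)=\{+\},\\
\delta(\ini,a)=\{(s_0,a,a)\}\quad\mbox{for }a\in\{-,0\}.
\end{gather*}
The instruction at $s$ contributes the entries below. They are written for the
first counter, and the second is symmetric.
\begin{itemize}
\item Increment and go to $s'$: $\delta((s,a,b),c)=\{(s',c,b)\}$ for
$(a,c)\in\Succ$.
\item If zero go to $s'$, otherwise decrement and go to $s''$:
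$\delta((s,a,b),\ini)=\{(s',a,b)\}$ for $a\neq+$, and
$\delta((s,a,b),c)=\{(s'',c,b)\}$ for $(c,a)\in\Succ$.
\item Halt: $\delta((s,a,b),\ini)=\{\acc\}$.
\end{itemize}
All other entries are $\{\err\}$.

Suppose the machine halts, with its counters bounded by $N$. Start a circuit with
gates $u_0,\ldots,u_N$, where $u_0$ has inputs $(\ini,\ini)$ and $u_{n+1}$ has
inputs $(u_n,\ini)$. In every run there is a $d$ such that each $u_n$ has value
$\hat n(d)$. Add a gate with inputs $(\ini,u_0)$, and then one gate for each
executed instruction. Its left input is the preceding gate. Its right input is
$u_n$ if a counter changes to $n$, and $\ini$ otherwise. These gates hold the
successive configurations evaluated at $d$, and the last one holds $\acc$.

Suppose the machine does not halt, and take any circuit. We construct one run for
each $d\in\mathbb N$, so that every gate receives a \emph{column}
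$\mathbb N\to Q$. We maintain that each column is constantly $\ini$, represents a
number, represents a reachable configuration, or takes the value $\err$
somewhere.

If an input column contains $\err$, so does the output, whatever we choose. For
inputs $(\ini,\ini)$ choose $\hat0$, and for $(\hat n,\ini)$ choose
$\widehat{n+1}$. In the remaining cases the output is forced. By the
characterizations of zero and successor, it contains $\err$ unless it represents
the initial configuration or the configuration following the left input. Hence no
column is constantly $\acc$, and the circuit is not accepting. \qed

\medskip
In both reductions the context will consist of
\[
\Phi\colon V\to V\to(V\to o)\to o,\qquad \Psi\colon V\to o,\qquad w_0\colon V,
\]
where $o$ is a ground type and $V$ carries codes of states. The term intended to
describe a circuit is
\begin{equation}\label{e:term}
\Phi\,w_{l_1}w_{r_1}(\lambda w_1.\,\Phi\,w_{l_2}w_{r_2}(\lambda w_2.\,\ldots\,
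\Phi\,w_{l_n}w_{r_n}(\lambda w_n.\,\Psi\,w_j)\ldots)).
\end{equation}

\subsection{The Reduction}

\begin{tw}\label{tw:undec}
If $\Alg$ has no cube term, then inhabitation and definability over $\Alg$ are
undecidable, already with four ground types.
\end{tw}
\paragraph{Proof.}
Fix $\mathbf 0,\mathbf 1$ from Corollary \ref{c:critical}, and let $G$ be a gate
system. By adding unused states we may assume that $Q=A^k$ and $|Q|\geq3$. Take
distinct ground types $o,\alpha,\beta,\gamma$ and put
\[
V=(\gamma^k\to\alpha)\to\beta .
\]
The code of $q\in Q$ is the evaluation functional $\code q\in A_V$, given by
$\code q(f)=f(q)$. Distinct states have distinct codes.

Besides $G$ we use a \emph{checking system} $G_{c,e}$ on $Q$ for each pair of
distinct states $c,e$. It has $\ini=\acc=c$ and $\err=e$. Its transition function
maps $(c,c)$ to $\{c\}$ and every other pair to $\{e\}$.

The task has the context above and ground type $o$. It has one row $(H,a,b)$ for
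all $a,b\in A$ and every system $H$ among $G$ and the $G_{c,e}$. The target of
this row is $a$, and its valuation is as follows:
\begin{align*}
w_0&=\code{\ini_H},\\
\Psi(u)&=\begin{cases}a&\mbox{if }u=\code{\acc_H},\\
b&\mbox{otherwise,}\end{cases}\\
\Phi(u,v,K)&=\begin{cases}
z&\mbox{if $u=\code p$, $v=\code q$, and $K\code r=z$ for all
$r\in\delta_H(p,q)$},\\
K\code{\err_H}&\mbox{if there are no such }p,q,z.
\end{cases}
\end{align*}
Note that $\Phi$ always returns a value of $K$. It reports a failure by passing
the error state to $K$. This will let us treat all constants at type $o$ as a
single term operation, even when $\Alg$ is not idempotent.

Lemmas \ref{l:complete} and \ref{l:correct} below show that the task is solvable
if and only if $G$ has an accepting circuit. The theorem then follows from Lemma
\ref{l:circuits} and Fact \ref{f:equiv}. \qed

\subsection{Correctness}

\begin{lem}\label{l:complete}
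For an accepting circuit of $G$, the term (\ref{e:term}) solves the task.
\end{lem}
\paragraph{Proof.}
Every circuit is accepting for every checking system. So fix a row $(H,a,b)$,
where the circuit is accepting for $H$. By downward induction on $m$, the part of
the term following the first $m$ gates has value $a$ whenever $w_0,\ldots,w_m$
code an initial segment of a run of $H$. Take $m=0$. \qed

\medskip
An arbitrary solution need not use variables as operands of $\Phi$ and $\Psi$.
However, an operand can obtain a code from only one variable.

\begin{lem}\label{l:operand}
Let $U$ be a long term of type $V$ with free variables among
$\Phi,\Psi,w_0,\ldots,w_n$. There are an index $j\leq n$ and a map
$\varphi\colon Q\to Q$ such that, under every valuation with
$w_i=\code{q_i}$ for all $i$,
\[
\sem U=\code p\quad\mbox{implies}\quad p=\varphi(q_j).
\]
\end{lem}
\paragraph{Proof.}
Write $U=\lambda f.U'$. The four ground types are distinct, so $U'$ is built by
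constants from terms $w_i(\lambda\vec y.N)$. Each such $N$ is built by constants
from terms $f\,t_1\ldots t_k$. Each $t_l$ is built by constants from $\vec y$.
Since $\code{q_i}$ evaluates its argument at $q_i$, we obtain
\[
\sem U(f)=s\bigl(f(\varphi_1(q_{j_1})),\ldots,f(\varphi_m(q_{j_m}))\bigr).
\]
Here the term operation $s$, the indices $j_l$ and the maps
$\varphi_l\colon Q\to Q$ depend only on $U$.

If $\sem U$ is never a code, there is nothing to prove. Otherwise, taking
constant functions for $f$ shows that $s$ is idempotent. Let $l$ be a critical
coordinate of $s$. Suppose $\sem U=\code p$, and let $f$ be $\mathbf 1$ at $p$
and $\mathbf 0$ elsewhere. Then $\sem U(f)=\mathbf 1$, so
$f(\varphi_l(q_{j_l}))=\mathbf 1$. This means that $\varphi_l(q_{j_l})=p$. \qed

\begin{lem}\label{l:correct}
If the task has a solution, then $G$ has an accepting circuit.
\end{lem}
\paragraph{Proof.}
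View a long solution $M$ as the tree of its subterms of type $o$. A node is an
application of a constant, a node $\Phi\,U\,U'(\lambda w.N)$ with the single
child $N$, or a leaf $\Psi\,U$. Contract the $\Phi$-nodes and replace the
$\Psi$-leaves by distinct variables. The result defines a term operation $s$.

\smallskip\noindent\emph{The critical branch.}
Fix a row $(H,a,b)$. An \emph{evaluation} of $M$ in this row assigns a state to
the variable bound at each $\Phi$-node, working from the root down. If the first
clause in the definition of $\Phi$ applies, with operands $\code p,\code q$, it
may assign any member of $\delta_H(p,q)$. Otherwise it assigns $\err_H$. In both
cases the node has the same value as its child, once the bound variable holds the
code of the assigned state. Hence, in every evaluation, the value of $M$ is $s$
applied to the values of the $\Psi$-leaves.

In the row $(G,a,a)$ all these leaves have value $a$, and the target is $a$.
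Therefore $s$ is idempotent. Fix a leaf $\Psi\,U$ at a critical coordinate of
$s$. In every evaluation of every row $(H,\mathbf 1,\mathbf 0)$ this leaf has
value $\mathbf 1$, that is,
\begin{equation}\label{e:leaf}
\sem U=\code{\acc_H}.
\end{equation}

Let $\Phi\,U_m\,U'_m(\lambda w_m.N_m)$, for $m=1,\ldots,n$, be the $\Phi$-nodes
on the branch from the root to this leaf. Lemma \ref{l:operand} gives an index
and a map $(l_m,\varphi_m)$ for $U_m$, likewise $(r_m,\varphi'_m)$ for $U'_m$,
and $(j,\varphi)$ for $U$. We have $l_m,r_m<m$. We claim that the wiring
$(l_m,r_m)$ with output $j$ is accepting for $G$.

\smallskip\noindent\emph{The checking systems.}
Fix an evaluation in each row $(G_{c,e},\mathbf 1,\mathbf 0)$, and let
$q^{c,e}_m\in\{c,e\}$ be the state of $w_m$. Call $m$ \emph{clean} if
$q_m^{c,e}=c$ for all $c\neq e$. For any map $\psi\colon Q\to Q$ we have:
\begin{equation}\label{e:clean}
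\mbox{if $\psi(q_m^{c,e})=c$ for all $c\neq e$, then $\psi=\mathrm{id}$ and $m$
is clean.}
\end{equation}
Indeed, such a $\psi$ is onto, so it is a bijection. Then
$\psi^{-1}(c)=q_m^{c,e}\in\{c,e\}$ for every $e\neq c$. There are at least two
choices of $e$, so $\psi^{-1}(c)=c$.

By (\ref{e:leaf}) and (\ref{e:clean}), $\varphi=\mathrm{id}$ and $j$ is clean. If
$m\geq1$ is clean, then in the evaluation for $G_{c,e}$ both $U_m$ and $U'_m$
must have value $\code c$. By (\ref{e:clean}) again,
$\varphi_m=\varphi'_m=\mathrm{id}$ and both $l_m$ and $r_m$ are clean.

\smallskip\noindent\emph{The system $G$.}
Let $p_0,\ldots,p_n$ be any run of the wiring in $G$. Consider an evaluation in
the row $(G,\mathbf 1,\mathbf 0)$ that assigns $p_m$ to $w_m$ whenever this is
allowed. Write $q_m$ for the state actually assigned. We show by induction that
$q_m\in\{p_m,\err\}$ for every clean $m$.

For $m=0$ both states are $\ini$. Let $m\geq1$ be clean, with $q_m\neq\err$. Then
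the first clause for $\Phi$ applied. Since $\varphi_m=\varphi'_m=\mathrm{id}$,
the operands were $\code{q_{l_m}}$ and $\code{q_{r_m}}$. Neither of these states
is $\err$, because $\err$ propagates. By the induction hypothesis they are
$p_{l_m}$ and $p_{r_m}$. So $p_m$ was allowed, and $q_m=p_m$.

Finally, (\ref{e:leaf}) and $\varphi=\mathrm{id}$ give $q_j=\acc\neq\err$. As $j$
is clean, $p_j=\acc$. \qed

\section{Finitary PCF}

Finitary PCF has one ground type $o$, interpreted by the flat domain
$\Bo=\{\bot,\ttt,\fff\}$. It has constants for these three values and a
conditional of type $o^3\to o$. In the \emph{Scott model}, $\Bo_o=\Bo$ and
$\Bo_{\sigma\to\tau}$ consists of the monotone functions, ordered pointwise.
Values in this section are taken in that model. Its domains are finite, so fixed
point operators are definable by iteration.

For a finite set $F$ of monotone functions $\Bo^m\to\Bo$, let $\PCF(F)$ be the
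language with additional constants for the members of $F$. Closed terms $M,N$ of
type $\sigma$ are \emph{observationally equivalent} if $\sem{CM}=\sem{CN}$ for
all closed $C\colon\sigma\to o$ of $\PCF(F)$.

Theorem \ref{tw:undec} does not settle this equivalence. We now have only one
ground type, and the values placed in the rows must themselves be definable.

\subsection{Pivotal Functions}

Call $\ttt$ and $\fff$ \emph{opposite}. Two tuples are \emph{consistent} if they
have an upper bound, that is, if they are opposite in no coordinate. A monotone
function $f$ is \emph{stable} if
$f(\vec x\wedge\vec y)=f(\vec x)\wedge f(\vec y)$ for all consistent
$\vec x,\vec y$, where $\wedge$ is the greatest lower bound. The constants of PCF
are stable, and stable functions are closed under composition.

\begin{df}\rm
A monotone function $f\colon\Bo^m\to\Bo$ is \emph{pivotal} if, whenever
$f(\vec x)$ and $f(\vec y)$ are opposite, there is a coordinate $j$ such that
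$x_j$ and $y_j$ are opposite and $f(\vec y[j:=\bot])=\bot$. We call $j$ a
\emph{pivot} of $\vec y$ against $\vec x$.
\end{df}

\begin{tw}\label{tw:pcf}
The following conditions are equivalent.
\begin{enumerate}
\item Observational equivalence in $\PCF(F)$ is decidable.
\item Definability of elements of the Scott model in $\PCF(F)$ is decidable.
\item $\PCF(F)$ defines a near-unanimity operation on $\Bo$.
\item Some member of $F$ is not pivotal.
\end{enumerate}
\end{tw}

We show that 4 implies 3, that 3 implies 1 and 2, and that 1 and 2 both fail when
4 fails. By considering long forms, we see that the definable first-order
functions are exactly the term operations of the algebra on $\Bo$ formed by the
constants.

\begin{lem}\label{l:nu}
Condition 4 implies condition 3.
\end{lem}
\paragraph{Proof.}
Suppose $f(\vec x)$ and $f(\vec y)$ are opposite and there is no pivot. Let $J$
be the set of coordinates in which $\vec x$ and $\vec y$ are opposite. Fix each
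argument $j\notin J$ at an upper bound of $x_j$ and $y_j$. Negate the remaining
arguments and the result where necessary. We get a definable function $g$ of
arity $n=|J|$ such that $g(\fff,\ldots,\fff)=\fff$, and $g$ returns $\ttt$
whenever at most one argument differs from $\ttt$. In particular $n\geq2$. Put
$g'(z_1,\ldots,z_n)=\neg g(\neg z_1,\ldots,\neg z_n)$ and
\[
h(z_{11},\ldots,z_{nn})=
g\bigl(g'(z_{11},\ldots,z_{1n}),\ldots,g'(z_{n1},\ldots,z_{nn})\bigr).
\]
If at most one argument differs from $\ttt$, then at most one inner value does,
and $h$ returns $\ttt$. If at most one argument differs from $\fff$, then all
inner values are $\fff$, and $h$ returns $\fff$. A tuple in which at most one
argument differs from $\bot$ lies below tuples of both these kinds. On such a
tuple $h$ returns $\bot$, by monotonicity. \qed

\begin{lem}\label{l:pcfdec}
Condition 3 implies conditions 1 and 2.
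\end{lem}
\paragraph{Proof.}
By Theorem \ref{tw:dec} we can list the definable elements of each $A_\sigma$ in
the full hierarchy over $A=\Bo$. Consider the logical relation between $A_\sigma$
and $\Bo_\sigma$ that is equality at $o$, and relates two functions when they map
related arguments to related results. By the standard induction on $\sigma$, it
is a computable partial function onto $\Bo_\sigma$. It relates the two values of
every closed term. Taking images therefore lists the definable elements of
$\Bo_\sigma$. To compare $M$ and $N$, apply all definable elements of
$\Bo_{\sigma\to o}$ to their values. \qed

\medskip
Let $\mathrm{conv}(p,q)$ be $\ttt$ if $p=\ttt$ or $q=\ttt$, and $\bot$ otherwise.
This is a parallel convergence tester. Part (iii) below is known from the study
of degrees of parallelism \cite{B,PP}.

\begin{lem}\label{l:pivotal}
(i) Stable functions are pivotal. (ii) Pivotal functions are closed under
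composition. (iii) Any unstable function defines $\mathrm{conv}$ over PCF.
\end{lem}
\paragraph{Proof.}
(i) Let $f(\vec x)$ and $f(\vec y)$ be opposite. By stability there is a least
$\vec z\leq\vec y$ with $f(\vec z)\neq\bot$. By monotonicity $\vec z$ is opposite
to $\vec x$ in some coordinate $j$. This $j$ is a pivot, since
$\vec y[j:=\bot]$ is not above $\vec z$.

(ii) Consider $f(g_1,\ldots,g_m)$. Take a pivot $i$ for $f$, of $\vec g(\vec y)$
against $\vec g(\vec x)$. Then take a pivot $j$ for $g_i$, of $\vec y$ against
$\vec x$. We have $\vec g(\vec y[j:=\bot])\leq\vec g(\vec y)[i:=\bot]$, so $j$ is
a pivot for the composition.

(iii) There are consistent $\vec x,\vec y$ with $f(\vec x)=f(\vec y)\neq\bot$ and
$f(\vec x\wedge\vec y)=\bot$. Supply the $j$-th argument of $f$ as follows. If
$x_j=y_j$, use this constant. If $x_j>y_j$, use ``if $p$ then $x_j$ else
$\bot$''. If $y_j>x_j$, use ``if $q$ then $y_j$ else $\bot$''. Negating the
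result if necessary gives $\mathrm{conv}(p,q)$. \qed

\subsection{The Reduction for Pivotal Functions}

From now on all members of $F$ are pivotal. By Lemma \ref{l:pivotal}, so are all
definable first-order functions. We choose a type $\kappa$ of \emph{bits} and two
definable elements $b_0,b_1$ of that type.
\begin{itemize}
\item \emph{The stable case}: all members of $F$ are stable. Take $\kappa=o$,
$b_0=\fff$ and $b_1=\ttt$.
\item \emph{The unstable case}: some member of $F$ is unstable. Take
$\kappa=o\to o\to o$ and the two sequential disjunctions
\[
b_0=\lambda xy.\,\mbox{if $x$ then $\ttt$ else $y$},\qquad
b_1=\lambda xy.\,\mbox{if $y$ then $\ttt$ else $x$}.
\]
\end{itemize}
In both cases,
\begin{equation}\label{e:bits}
\mbox{no definable element is above both $b_0$ and $b_1$.}
\end{equation}
This is clear in the stable case. In the unstable case the two bits do have an
upper bound, namely parallel-or. But an upper bound is not pivotal, as
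$(\ttt,\ttt)$ has no pivot against $(\fff,\fff)$.

Let $G$ be a gate system with $|Q|\geq3$. Give its states distinct codes
$\code q\in\{b_0,b_1\}^k$, and let $\code\bot$ be the tuple of $k$ least
elements. A \emph{datum} is a pair $d=(p,q)\in(Q\cup\{\bot\})^2$. Its code
$\code d$ is the concatenation of the two \emph{halves} $\code p$ and $\code q$.
Now $V$ stands for a list of $2k$ copies of $\kappa$. A variable or a term of
type $V$ is a list of variables or terms.

As in \cite{L2}, additional rows will constrain the shape of a solution. Our rows
form a dictatorship test, in the spirit of the long code tests of \cite{BGS}. The
\emph{test sets} are
\[
\{(\bot,\bot)\},\qquad Q\times\{\bot\},\qquad\{\bot\}\times Q,\qquad
T_h=\{(q,h(q)):q\in Q\},
\]
where $h$ ranges over all maps $Q\to Q$. For a test set $T$, write
$u\sqsupseteq T$ if $u\geq\code d$ for some $d\in T$. The expression $[P]$
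denotes $\ttt$ if the condition $P$ holds, and $\bot$ otherwise. The task has
three kinds of rows.

\subsubsection{Test Rows:}
For each test set $T$ and each $d\in T$ there is a row with target $\ttt$ and
\begin{gather*}
w_0=\code d,\qquad \Psi(u)=[\,u\sqsupseteq T\,],\\
\Phi(u,v,K)=[\,u\sqsupseteq T,\ v\sqsupseteq T,\mbox{ and }K\code{d'}=\ttt
\mbox{ for all }d'\in T\,].
\end{gather*}

\subsubsection{The Circuit Row:}
The target is $\ttt$, and
\[
w_0=\code{(\ini,\bot)},\qquad\Psi(u)=[\,u\geq\code{(\acc,\bot)}\,].
\]
The value $\Phi(u,v,K)$ is $\ttt$ if there are $p,q\in Q$ such that
$u\geq\code{(p,\bot)}$, $v\geq\code{(q,\bot)}$, and $K\code{(r,\bot)}=\ttt$ for
all $r\in\delta(p,q)$. Otherwise it is $\bot$.

\subsubsection{The Negative Row:}
The target is $\fff$, and
\[
w_0=\code{(\bot,\bot)},\qquad\Psi(u)=\fff,\qquad
\Phi(u,v,K)=K\code{(\bot,\bot)}.
\]

\begin{fact}\label{f:definable}
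All values assigned by these rows are definable in $\PCF(F)$, by terms computable
from $G$.
\end{fact}
\paragraph{Proof.}
The conditional defines $[z=\ttt]$, $[z=\fff]$, and conjunctions of such tests.

Consider the stable case. The codes with which a given row compares $u$ or $v$
all have $\bot$ in the same positions. Read the other positions one by one,
branch on the results, and perform the required tests of $K$.

In the unstable case, $z\geq b_0$ is the conjunction of $z(\ttt,\bot)=\ttt$,
$z(\fff,\ttt)=\ttt$ and $z(\fff,\fff)=\fff$. The condition $z\geq b_1$ is
symmetric. All conditions in the rows are thus built from definable tests by
finite conjunctions and disjunctions. The disjunctions are definable by
$\mathrm{conv}$. \qed

\subsection{Correctness for PCF}

We first show that the test rows force an operand to behave as a variable. We use
the finite case of a familiar description of ultrafilters (cf.\ \cite{GH}).

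\begin{lem}\label{l:proj}
Let $|Q|\geq3$, let $I$ be a finite nonempty set, and let $f\colon Q^I\to Q$
satisfy $f(h\circ y)=h(f(y))$ for all $y\in Q^I$ and all $h\colon Q\to Q$. Then
$f$ is a projection.
\end{lem}
\paragraph{Proof.}
Name two of the states $0$ and $1$. Call $X\subseteq I$ \emph{large} if $f$ maps
its characteristic function to $1$. Taking for $h$ the characteristic function of
$\{q\}$, we see that $f(y)=q$ if and only if $y^{-1}(q)$ is large. A constant $y$
has at least two empty fibres, so $\emptyset$ is not large. It follows that in
every partition of $I$ into three possibly empty parts exactly one part is large.

Take a minimal large set $X$. Its complement is not large. If $X$ were split into
two nonempty parts, one of them would be large. So $X=\{j\}$ for some $j$. No set
disjoint from $\{j\}$ is large, and hence $f(y)=y_j$. \qed

\medskip
A \emph{$T$-valuation} of $\Phi,\Psi,w_0,\ldots,w_n$ interprets $\Phi$ and $\Psi$
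as in the test rows for $T$, and each $w_i$ by the code of some member of $T$.
The \emph{circuit valuation} of $\vec q\in Q^{n+1}$ interprets $\Phi$ and $\Psi$
as in the circuit row, and each $w_i$ by $\code{(q_i,\bot)}$.

\begin{lem}\label{l:pcfoperand}
Let $U$ have type $V$ and free variables among $\Phi,\Psi,w_0,\ldots,w_n$.
Suppose that $\sem U\rho\sqsupseteq T$ for every test set $T$ and every
$T$-valuation $\rho$. Then there is $j\leq n$ such that, under the circuit
valuation of any $\vec q$ and for any $p\in Q$,
\[
\sem U\geq\code{(p,\bot)}\quad\mbox{implies}\quad p=q_j .
\]
\end{lem}
\paragraph{Proof.}
For $y,z\in(Q\cup\{\bot\})^{n+1}$, let $W(y,z)$ be the value of $U$ when
$w_i=\code{(y_i,z_i)}$ and both $\Phi$ and $\Psi$ are constantly $\ttt$. The map
$W$ is monotone. It bounds from above the value of $U$ under every $T$-valuation
or circuit valuation with the same data. The components of $W(y,z)$ are
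definable. By (\ref{e:bits}), each of its halves is therefore above the code of
at most one state.

Let $y,z\in Q^{n+1}$. By the test set $Q\times\{\bot\}$, the first half of
$W(y,\vec\bot)$ is above the code of a state $f(y)$. By the test set
$\{\bot\}\times Q$, the second half of $W(\vec\bot,z)$ is above the code of a
state $g(z)$. By monotonicity,
\[
W(y,z)\geq\code{(f(y),g(z))}.
\]
The test set $T_h$ gives $W(y,h\circ y)\geq\code{(q,h(q))}$ for some $q$.
Uniqueness of the coded states now yields $g(h\circ y)=h(f(y))$. Taking
$h=\mathrm{id}$ shows that $g=f$. By Lemma \ref{l:proj}, $f$ is the projection on
some coordinate $j$.

If $\sem U\geq\code{(p,\bot)}$ under the circuit valuation of $\vec q$, then the
first half of $W(\vec q,\vec\bot)$ is above $\code p$. Hence $p=f(\vec q)=q_j$.
\qed

\medskip
For a wiring $L$ of length $n$, let $\Pos(L)$ consist of all $T$-valuations of
$\Phi,\Psi,w_0,\ldots,w_n$, for all $T$, together with the circuit valuations of
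the runs of $L$. Let $\nu_n$ extend the negative row by giving every $w_i$ the
value $\code{(\bot,\bot)}$. A term of type $o$ in these variables \emph{separates
for $L$} if it has value $\ttt$ throughout $\Pos(L)$ and value $\fff$ at $\nu_n$.
The solutions of the task are exactly the terms that separate for the empty
wiring.

\begin{lem}\label{l:head}
If a long term separates for $L$, then so does one of its subterms with head
$\Phi$ or $\Psi$, possibly the term itself.
\end{lem}
\paragraph{Proof.}
Write the term as $s(N_1,\ldots,N_m)$, where $s$ is built from constants and each
$N_i$ has type $o$ and a variable as its head. The function $s$ is pivotal. Write
$\vec N(\rho)$ for the tuple of values of the $N_i$. Let $\rho_\bot\in\Pos(L)$ be
the valuation for the test set $\{(\bot,\bot)\}$. There are two kinds of $N_i$.
\begin{itemize}
\item If the head is a component of some $w_l$, then $\sem{N_i}\rho_\bot=\bot$.
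\item If the head is $\Phi$ or $\Psi$, then $\sem{N_i}\rho\leq\ttt$ for all
$\rho\in\Pos(L)$.
\end{itemize}

In the stable case, take a pivot $j$ of $\vec N(\rho_\bot)$ against
$\vec N(\nu_n)$. Then $\sem{N_j}\rho_\bot\neq\bot$, so $N_j$ is of the second
kind, and its value at $\nu_n$ is $\fff$. For $\rho\in\Pos(L)$, the two items
above show that $\vec N(\rho)$ and $\vec N(\rho_\bot)$ are consistent. Since $s$
is stable, it returns $\ttt$ on their meet. As $j$ is a pivot, the $j$-th
coordinate of the meet is not $\bot$. Hence $\sem{N_j}\rho=\ttt$.

In the unstable case, all members of $\Pos(L)$ lie below one valuation
$\rho^\top$. It makes $\Phi$ and $\Psi$ constantly $\ttt$, and interprets every
component of every $w_l$ by parallel-or. (This valuation need not be definable.)
The term has value $\ttt$ at $\rho^\top$. Take a pivot $j$ of
$\vec N(\rho^\top)$ against $\vec N(\nu_n)$. By monotonicity of $s$, we have
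$\sem{N_j}\rho\neq\bot$ for all $\rho\in\Pos(L)$. Taking $\rho=\rho_\bot$ shows
that $N_j$ is of the second kind. So it has value $\ttt$ on $\Pos(L)$ and at
$\rho^\top$, and value $\fff$ at $\nu_n$. \qed

\begin{lem}\label{l:pcfcorrect}
The task has a solution in $\PCF(F)$ if and only if $G$ has an accepting circuit.
\end{lem}
\paragraph{Proof.}
$(\Leftarrow)$ Take the term (\ref{e:term}). In a test row for $T$, its variables
range over codes of members of $T$, so every test succeeds. In the circuit row
they range over runs, and every run has output $\acc$. In the negative row the
value $\fff$ passes from $\Psi$ to the root.

$(\Rightarrow)$ We show, by induction on the size of a long term $N$, that if $N$
separates for some wiring $L$, then $G$ has an accepting circuit. Let $n$ be the
length of $L$. By Lemma \ref{l:head} it is enough to consider two cases.
\begin{itemize}
\item $N=\Psi\,U$. The $T$-valuations show that Lemma \ref{l:pcfoperand} applies
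to $U$. Let $j$ be the index it gives. Under the circuit valuation of each run
$\vec q$ we have $\sem U\geq\code{(\acc,\bot)}$, so $q_j=\acc$. Thus $L$ with
output $j$ is accepting.
\item $N=\Phi\,U\,U'(\lambda w_{n+1}.N')$. The $T$-valuations show that Lemma
\ref{l:pcfoperand} applies to $U$ and to $U'$, giving indices $l$ and $r$. They
also show that $N'$ has value $\ttt$ under every $T$-valuation of the enlarged
context. Let $L'$ extend $L$ by the pair $(l,r)$.

Take a run $\vec q$ of $L$. Under its circuit valuation $N$ has value $\ttt$, and
the two states witnessing this must be $q_l$ and $q_r$. Hence $N'$ has value
$\ttt$ for every extension of $\vec q$ to a run of $L'$. Finally,
$\sem{N'}\nu_{n+1}=\sem N\nu_n=\fff$. So $N'$ separates for $L'$, and the
induction hypothesis applies. \qed
\end{itemize}

\paragraph{Proof of Theorem \ref{tw:pcf}.}
By Lemmas \ref{l:nu} and \ref{l:pcfdec}, it remains to refute conditions 1 and 2
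when all members of $F$ are pivotal. By Lemmas \ref{l:circuits} and
\ref{l:pcfcorrect}, solvability of our tasks is undecidable. Let $\sigma$ be the
type obtained by abstracting $\Phi,\Psi,w_0$ from a term of type $o$. A task is
solvable exactly when some member of a computable finite subset of $\Bo_\sigma$
is definable. So condition 2 fails.

By Fact \ref{f:definable} we can compute a closed term $E\colon\sigma\to o$ with
\[
\sem E(e)=[\,e\,\rho(\Phi)\,\rho(\Psi)\,\rho(w_0)=a
\mbox{ for every row }(\rho,a)\,].
\]
Let $E_0=\lambda e.\bot$. If $M$ solves the task, then the argument
$\lambda\Phi\Psi w_0.M$ distinguishes $E$ from $E_0$.

Suppose there is no solution. Then $E$ and $E_0$ both return $\bot$ on all closed
arguments. A closed long term of type $(\sigma\to o)\to o$ has the form
$\lambda z.\,s(zP_1,\ldots,zP_m)$, with $s$ built from constants. Substituting
$E$ or $E_0$ for $z$ makes every $P_i$ closed, so both results have the value
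$s(\bot,\ldots,\bot)$. Thus $E$ and $E_0$ are observationally equivalent exactly
when the task has no solution, and condition 1 fails. \qed

\begin{cor}
Observational equivalence is undecidable in finitary PCF extended by any finite
set of stable first-order functions, with or without $\mathrm{conv}$. It is
decidable for some extensions that do not define parallel-or.
\end{cor}
\paragraph{Proof.}
Stable functions are pivotal. So is $\mathrm{conv}$, since it never returns
$\fff$.

For $n\geq4$, let $v_n$ return $b$ when at least $n-1$ of its $n$ arguments equal
$b$, and $\bot$ when there is no such $b$. This is a monotone near-unanimity
operation, so equivalence in $\PCF(\{v_n\})$ is decidable. Consider Sieber's
relation \cite{Si} consisting of the triples that are constant or contain $\bot$.
It is preserved by the constants of PCF. It is also preserved by $v_n$: for three
inputs with defined results, there is a coordinate at which each input agrees
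with its result. Parallel-or does not preserve it, because it maps
$(\ttt,\bot,\fff)$ and $(\bot,\ttt,\fff)$ to $(\ttt,\ttt,\fff)$. So $v_n$ does
not define parallel-or. \qed

\end{document}
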